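\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\MD}{\mathcal{D}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\SPS}{\Sigma\Pi\Sigma}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ess}{Ess}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
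\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Deterministic polynomial time reconstruction of depth-3, constant top fan-in circuits over characteristic zero fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $\SPS(k)$ circuit computes a sum of $k$ products of affine forms. For every constant $k$ we give a deterministic $poly(n,d)$ time algorithm that reconstructs an $n$-variate, degree $d$ circuit of this kind from blackbox queries, over any field of characteristic zero in which univariate polynomials can be factored. Over $\Q$ the bit complexity is polynomial.

With no assumption on the circuit, the output is a generalized $\SPS(k)$ circuit: each of its at most $k$ terms is a product of affine forms times a polynomial in a constant number of linear forms. If every two gates have simple rank above an explicit constant $D_k=O(2^k)$, the output is the original circuit.

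Sinha gave a randomized polynomial time algorithm for $k=2$ under a rank assumption. For $k\ge3$ the best previous algorithms, by Saraf and Shringi and by Saraf, Shringi and Varadarajan, are randomized, take quasi-polynomial time and output generalized circuits.

Our main tool is a rank bound for identities whose coefficients are bounded degree polynomials in the reciprocals of arbitrarily many affine forms. We prove it by counting the zeros of a Hessian determinant. It reduces the recovery of the gates from a list of candidate forms to linear algebra. It also gives a substitute for Brill's equations for every top fan-in, from which we obtain the list.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

The reconstruction problem asks for a small arithmetic circuit computing a polynomial that we can only evaluate. We study it for $\SPS(k)$ circuits, which compute polynomials
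\[
f=T_1+\dots+T_k\in\F[x_1,\dots,x_n]
\]
in which every gate $T_i$ is a product of affine forms. To compare two gates, cancel their common factors and take the dimension of the span of the linear parts of the remaining factors. We call this number $\rk(T_i/T_j)$. For homogeneous gates it is the \emph{simple rank} of $T_i+T_j$.

Sinha \cite{Sin16} reconstructed $\SPS(2)$ circuits in characteristic zero in randomized polynomial time, assuming that the simple rank exceeds a large constant. He posed three problems: to lower that constant to his uniqueness threshold of $48$, to handle every constant $k$, and to remove the randomness. Saraf and Shringi \cite{SS25} later treated $k=3$, and Saraf, Shringi and Varadarajan \cite{SSV25} treated every constant $k$, both in randomized quasi-polynomial time. We give a deterministic polynomial time algorithm for every constant $k$.

A \emph{step} is a field operation, a zero test, a blackbox query, or the factorization of a univariate polynomial over $\F$. Finding roots is necessary already to recover the factors of a single gate.

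\begin{theorem}[$\SPS_\F(k)$ Reconstruction Theorem]\label{main}
Fix $k\ge1$ and a field $\F$ of characteristic zero. Let $f=T_1+\dots+T_{k'}\in\F[x_1,\dots,x_n]$, where $k'\le k$ and each $T_i$ is a nonzero product of at most $d$ affine forms over $\F$, with $d\ge2$. There is a deterministic algorithm which, given $n$, $d$ and blackbox access to $f$, takes $n^3d^{O_k(1)}$ steps and behaves as follows.
\begin{enumerate}
\item It always outputs an expression
\[
f=\sum_{i=1}^{s}G_i\cdot h_i(y_1,\dots,y_r),\qquad s\le k,\quad r\le4^kD_k,
\]
over $\F$. Here the $G_i$ are products of affine forms, the $y_j$ are linear forms, the $h_i$ are polynomials given by their coefficients, and every summand has degree at most $d$.
\item If $\rk(T_i/T_j)>D_{k'}$ for all $i\ne j$, then it outputs the gates $T_1,\dots,T_{k'}$, in factored form.
\end{enumerate}
Over $\Q$, or over a fixed number field, the bit complexity is polynomial in $n$, $d$ and the bit length of the coefficients of the circuit.
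\end{theorem}

\begin{mdframed}
\begin{definition}\label{constants}
For $s\ge1$ and $t\ge0$ we use the following constants.
\begin{enumerate}
\item $\beta(s,t)=8(s-1)t+4(s-1)(s-2)$.
\item $b_s=\beta\bigl(s,\binom{s+1}{2}\bigr)=4(s-1)(s^2+2s-2)$.
\item $D_0=\rho_0=0$, \ $D_s=\rho_{s-1}+b_s$, \ and $\rho_s=D_1+\dots+D_s$.
\end{enumerate}
Thus $D_1=0$, $D_2=24$ and $D_3=128$. Since $\rho_s=2\rho_{s-1}+b_s$, we have $D_s=O(2^s)$.
\end{definition}
\end{mdframed}

For $k=2$ the theorem recovers the circuit as soon as the simple rank is at least $25$. So it answers all three of Sinha's questions. The expression in part 1 is a \emph{generalized $\SPS(k)$ circuit} in the sense of Karnin and Shpilka \cite{KS09}, which is also the form of the output in \cite{SS25,SSV25}. Expanding the $h_i$ turns it into an ordinary depth three circuit of polynomial size. When some gates are close to each other, we do not claim to find an ordinary circuit of top fan-in $k$.

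There are two obstacles to extending the method of \cite{Sin16} in polynomial time.
\begin{itemize}
\item Candidate forms are found there with Brill's equations, which recognize a single product. For larger $k$ one has to recognize a sum of $k-1$ products.
\item A gate is assembled by gluing its restrictions to subspaces. The gluing available for general $k$ \cite{Shp09,KS09} uses a logarithmic number of restrictions, and guessing them takes quasi-polynomial time.
\end{itemize}
We deal with both through linear differential equations satisfied by $f$. Their existence is our test for having few gates, and their common solutions form the span of the gates.

\subsection{Previous Work and Connections}

The worst-case algorithms closest to ours are the following.
\begin{itemize}
\item Shpilka \cite{Shp09} for $k=2$, and Karnin and Shpilka \cite{KS09} for constant $k$, work over small finite fields in quasi-polynomial time.
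\item Sinha treats $k=2$ in characteristic zero \cite{Sin16} and over large finite fields \cite{Sin22}. These algorithms are randomized, and run in polynomial time when the rank is high.
\item Saraf and Shringi \cite{SS25} treat $k=3$ over $\R$ and $\C$. Saraf, Shringi and Varadarajan \cite{SSV25} treat constant $k$ over $\R$, $\C$ and finite fields of large characteristic. Our theorem does not cover finite fields.
\item Bhargava, Saraf and Volkovich \cite{BSV21} obtain polynomial time for constant $k$ when the circuit is multilinear or is a sum of powers.
\end{itemize}
Kayal and Saha \cite{KaSa19} allow large top fan-in under a non-degeneracy assumption. To our knowledge no worst-case polynomial time algorithm, even a randomized one, was known for $\SPS(3)$ circuits in characteristic zero.

Several of our ideas come from earlier work. Projecting to few variables and lifting back is due to Shpilka \cite{Shp09}. Merging close gates, and derandomizing the projection with the matrices of Gabizon and Raz \cite{GR08}, are due to Karnin and Shpilka \cite{KS09,KS11}. Taking as candidates the forms modulo which $f$ loses a gate follows \cite{Sin16}, where a version of the construction is credited to Kayal and Saraf.

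Reconstruction through an annihilating operator obtained from a Wronskian appears in the work of Garc\'ia-Marco, Koiran and Pecatte \cite{GKP17} and of Kaplan, Shpilka and Tal \cite{KST26}. In those papers the summands are high powers, and this forces the operator to annihilate each summand. Our gates may be squarefree, so we need a different reason. Logarithmic derivatives were applied to circuits of bounded top fan-in by Dutta, Dwivedi and Saxena \cite{DDS21}.

Finally, Pereira and Yuzvinsky \cite{PY08} studied pencils of hypersurfaces that contain three products of linear forms. They show that a Jacobian determinant is nonzero, and compare its degree with its order of vanishing on special hyperplanes. Lemmas \ref{hessian} and \ref{count} adapt that idea.

\subsection{Depth 3 Circuits and Their Representations}

Let $\K$ be the algebraic closure of $\F$. Objects are defined over $\K$ unless we say otherwise. A \emph{form} is a polynomial $\ell$ of degree exactly one, and $\vec\ell=\ell-\ell(0)$ is its linear part. A form is \emph{normal} if the first nonzero coefficient of $\vec\ell$ is $1$.

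\begin{definition}[Split Function, Gate, Rank]
A \emph{split function} is a finite product $T=c\prod_\ell\ell^{e_\ell}$ over distinct normal forms, with $c\in\K^*$ and $e_\ell\in\Z$. Its \emph{support} is $\ML(T)=\{\ell:e_\ell\ne0\}$, and $\rk T=\dim\spn\{\vec\ell:\ell\in\ML(T)\}$. A \emph{gate} is a split function with all $e_\ell\ge0$.
\end{definition}

For a space $H$ of homogeneous linear polynomials, $\K[H]$ and $\K(H)$ are the ring and the field it generates, and $H^\perp$ is its set of common zeros.

\begin{definition}[Representation]
An \emph{$(s,r)$-representation} of $f$ is an expression $f=\sum_{i=1}^sG_ih_i$, where the $G_i$ are gates and the $h_i$ are nonzero elements of $\K[H]$, for one space $H$ of dimension at most $r$. Its \emph{terms} are the $T_i=G_ih_i$, and its \emph{degree} is $\max_i\deg T_i$. It is \emph{over $\F$} if $H$, the $h_i$, and the scalars and forms in the $G_i$ are defined over $\F$.

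The representation is \emph{$D$-separated} if $\rk(G_i/G_j)>D$ for all $i\ne j$. It is \emph{wide} if it is $(D_s+3r)$-separated.
\end{definition}

An $(s,0)$-representation is just a sum of $s$ gates. The empty sum represents $0$. The next lemma is proved in Appendix \ref{appintro}.

\begin{lemma}[Merging]\label{merge}
\leavevmode
\begin{enumerate}
\item A polynomial with an $(s,r)$-representation, where $s\le k$, has a wide $(s',r')$-representation with $s'\le s$ and $r'\le4^k(r+D_k)$, over the same field and of no larger degree.
\item If $g$ is a sum of at most $k$ gates, then there are $j\le k$ and a subspace $L$ of codimension at most $\rho_k$ such that $g|_{a+L}$ has a wide $(j,0)$-representation for generic $a$.
\end{enumerate}
\end{lemma}

Throughout, \emph{generic} means outside the zero set of some nonzero polynomial.

\subsection{Uniqueness of Representation}

For a set $\MC$ of normal forms, define
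\[
\MA_t(\MC)=\spn_\K\Bigl\{\frac1{\ell_1\cdots\ell_j}\ :\ 0\le j\le t,\ \ \ell_1,\dots,\ell_j\in\MC\Bigr\},
\]
with repetitions allowed. We write $\MA_t$ when $\MC$ consists of all normal forms, and $\K(H)\MA_t$ for the $\K(H)$-span of $\MA_t$. An element of $\MA_t$ may involve any number of forms. Our main structural result is the following.

\begin{theorem}[Independence]\label{indep}
Let $\dim H\le r$, and let $G_1,\dots,G_s$ be split functions with $\rk(G_i/G_j)>r+\beta(s,t)$ for all $i\ne j$. If $\sum_iG_iA_i=0$ with $A_i\in\K(H)\MA_t$, then every $A_i$ is zero.
\end{theorem}

For $t=r=0$ this is, up to the constant, a consequence of the rank bounds for depth three identities \cite{KaS09,SS13}. We need $t>0$, where expanding the $A_i$ gives an identity of unbounded top fan-in. The proof is in Appendix \ref{apptools}, and it uses no Sylvester--Gallai theorem. The same tools give uniqueness, which is proved in Appendix \ref{appintro}.

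\begin{theorem}[Uniqueness]\label{unique}
Suppose $f$ has a $(b_s+2r)$-separated $(s,r)$-representation with $s\ge1$, for instance a wide one. Then every $(s',r)$-representation of $f$ with $s'\le s$ has the same terms, up to order.
\end{theorem}

\subsection{Notation and Standard Tools}

We write $[n]=\{1,\dots,n\}$. For a multi-index $\gamma$, $\partial^\gamma$ is the corresponding partial derivative, of order $|\gamma|$. The logarithmic derivatives of a split function $G$ lie in $\MA_1(\ML(G))$. Hence, if $\ML(G)\subseteq\MC$, $A\in\MA_t(\MC)$ and $h\in\K(H)$, then
\begin{equation}\label{deriv}
\partial^\gamma(GA)\in G\cdot\MA_{t+|\gamma|}(\MC),\qquad
\partial^\gamma(Gh)\in G\cdot\K(H)\MA_{|\gamma|}.
\end{equation}

For a nonzero polynomial $g$ over $\F$, let $\Ess(g)$ be the smallest $H$ with $g\in\F[H]$. It is the annihilator of $\{v:\partial_vg=0\}$, so it can be found by linear algebra \cite{Car06}. Every factor of $g$ lies in $\F[\Ess(g)]$. It follows that $\Ess(g)$ is the sum of the spaces $\Ess(g')$ over the irreducible factors $g'$ of $g$.

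A sequence $\Gamma=(\gamma_0,\dots,\gamma_j)$ of multi-indices is \emph{admissible} if $|\gamma_\nu|\le\nu$ for all $\nu$. Put $W_\Gamma(F_0,\dots,F_j)=\det(\partial^{\gamma_\nu}F_i)_{i,\nu}$. Polynomials in a bounded number of variables are always stored densely. We use four known results.

\begin{fact}[Generalized Wronskians; see \cite{BD10}]\label{wronsk}
In characteristic zero, rational functions $F_0,\dots,F_j$ are linearly independent over the constants if and only if $W_\Gamma(F_0,\dots,F_j)\ne0$ for some admissible $\Gamma$.
\end{fact}

\begin{fact}[Quantifier elimination \cite{Hei83,CG84,FGM90}]\label{qe}
Consider first-order formulas built from polynomial equations over $\F$, with a bounded number of variables and quantifiers. A quantifier-free formula over $\F$ that defines the same set over $\K$ can be computed deterministically in polynomially many steps. Over $\Q$ the bit complexity is polynomial.
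\end{fact}

The bit bound extends to a fixed number field by treating a generator as one more free variable.

\begin{fact}[Factoring \cite{LLL82,Kal85,Len87,Lec07}]\label{factor}
A polynomial over $\F$ in a bounded number of variables can be factored into irreducibles deterministically in polynomially many steps. Over $\Q$ or a fixed number field the bit complexity is polynomial.
\end{fact}

\begin{fact}[Rank preserving matrices \cite{GR08}]\label{gr}
Let $V_m(\alpha)=(\alpha^{ij})_{i\in[m],j\in[n]}$. For a subspace $U\subseteq\K^n$ of dimension at most $m$, the map $V_m(\alpha)$ is injective on $U$ for all but at most $nm^2$ values of $\alpha$.
\end{fact}

\subsection{Summary of Technical Ideas}

After a projection we may assume that the number of variables is constant. The algorithm then rests on two reductions.

\paragraph{From candidates to gates.}
Suppose a known set $\MC$ contains the supports of all $k$ gates. Then $f$ satisfies differential equations of order at most $k$ with coefficients in $\MA_t(\MC)$, where $t=\binom{k+1}2$. This space has polynomial dimension, so we can compute all such equations. By Theorem \ref{indep} each gate satisfies all of them, and this determines the span of the gates.

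\paragraph{From fan-in $k-1$ to candidates for fan-in $k$.}
The existence of such equations is a condition on the ranks of some matrices. It therefore makes sense for a polynomial whose coefficients depend on a few parameters. We apply the condition for $k-1$ gates to the restriction of $f$ to an unknown hyperplane. Every factor of a gate passes this test, and only finitely many hyperplanes pass. Eliminating quantifiers produces $\MC$.

\medskip
The two reductions alternate $k$ times, and each round adds a constant number of parameters. Gates that are close to each other are merged into one term $G_ih_i$. Applied to subspaces of higher codimension, the same test also finds the factors of the $h_i$.

\section{An Illustrative Example}

This section is only motivation. Let $f=T_1+T_2$ have a constant number of variables, and assume $\rk(T_1/T_2)>24$.

\subsection{Candidate Linear Forms}

If $\ell$ divides one of the gates, then $f|_{\ell=0}$ is a gate or zero. The converse can fail, because two distant gates may become close on a hyperplane. For example,
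\begin{equation}\label{collapse}
\frac{(z_1+y)\cdots(z_N+y)}{z_1\cdots z_N}
\end{equation}
has rank $N+1$, and restricts to $1$ on $y=0$. However, the Hessian matrix of $\log(T_1/T_2)$ has rank exactly $\rk(T_1/T_2)$, and restricting a bilinear form to a hyperplane lowers its rank by at most two. So a hyperplane on which the rank drops by more than two lies in the zero set of a fixed nonzero minor. This leaves a finite set $\MC$ of candidates.

\subsection{Reconstruction Algorithm}

For a directional derivative $\partial$, the operator
\[
w\longmapsto\det\begin{pmatrix}
1&1&w\\ \partial T_1/T_1&\partial T_2/T_2&\partial w\\ \partial^2T_1/T_1&\partial^2T_2/T_2&\partial^2w
\end{pmatrix}
\]
annihilates $f$. We do not know this operator, but we know that its coefficient of $\partial^j$ lies in $\MA_{3-j}(\MC)$. So we compute all operators $\Theta$ of this shape with $\Theta f=0$, which is a linear system in $O(|\MC|^3)$ unknowns.

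For each solution, $\Theta T_i=T_iA_i$ with $A_i\in\MA_3$, and $T_1A_1+T_2A_2=0$. Theorem \ref{indep}, with $\beta(2,3)=24$, gives $\Theta T_1=\Theta T_2=0$. Once mixed derivatives are allowed, the common kernel of the solutions is exactly $\spn\{T_1,T_2\}$. One divisibility or degree condition then isolates each gate within this plane.

\section{Reconstruction in Few Variables}\label{low}

In this section $s\ge1$, $r\ge0$ and the number $m$ of variables are constants.

\begin{theorem}\label{lowthm}
Suppose $f\in\F[x_1,\dots,x_m]$ has a wide $(s,r)$-representation over $\F$ of degree at most $d$. Given $d$ and the coefficients of $f$, its terms can be computed deterministically in $poly(d)$ steps.
\end{theorem}

\subsection{Outline of the Algorithm}

Subsection \ref{easy} treats a sum of gates whose factors belong to a known list. Subsection \ref{cand} computes a nonzero polynomial $P$ that is divisible by every irreducible factor of every term. Subsection \ref{allcases} finds the space $H$ from the factors of $P$, and restricts $f$ to a coset of $H^\perp$, where the first case applies.

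\subsection{Easy Case: the Candidates Are Known}\label{easy}

\begin{lemma}\label{easylemma}
Let $g=T_1+\dots+T_s$ be a $b_s$-separated sum of gates over $\F$, in at most $m$ variables and of degree at most $d$. Given $g$ and a finite set $\MC\supseteq\bigcup_i\ML(T_i)$ of normal forms over $\F$, the gates can be computed in $poly(d,|\MC|)$ steps.
\end{lemma}

\begin{proof}
Put $t=\binom{s+1}2$. Let $\MD$ be the $\F$-space of operators $\sum_{|\gamma|\le s}A_\gamma\partial^\gamma$, where $A_\gamma$ is an $\F$-linear combination of the products that span $\MA_{t-|\gamma|}(\MC)$. It has an explicit spanning set of polynomial size. After clearing denominators, two linear systems give
\[
\MD_g=\{\Theta\in\MD:\Theta g=0\},\qquad
E=\{w\in\F[x]:\deg w\le d,\ \Theta w=0\text{ for all }\Theta\in\MD_g\}.
\]

We claim that $E=\spn_\F\{T_1,\dots,T_s\}$. If $\Theta\in\MD_g$, then $\Theta T_i\in T_i\MA_t$ by \eqref{deriv}, and $\sum_i\Theta T_i=0$. Since $b_s=\beta(s,t)$, Theorem \ref{indep} gives $\Theta T_i=0$. So $T_i\in E$. The same theorem shows that the $T_i$ are linearly independent.

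Conversely, for an admissible $\Gamma=(\gamma_0,\dots,\gamma_s)$ consider the operator
\[
w\longmapsto\frac{W_\Gamma(T_1,\dots,T_s,w)}{T_1\cdots T_s}.
\]
By \eqref{deriv}, the cofactor of $\partial^{\gamma_\nu}w$ lies in $\MA_{t-\nu}(\MC)\subseteq\MA_{t-|\gamma_\nu|}(\MC)$, with coefficients in $\F$. The operator annihilates $g$, so it belongs to $\MD_g$. Hence all these Wronskians vanish when $w\in E$. By Fact \ref{wronsk}, $w$ is a linear combination of the $T_i$. This proves the claim.

Now consider the subspaces $\{w\in E:\ell^e\mid w\}$ and $\{w\in E:\deg w\le e\}$, for $\ell\in\MC$ and $0\le e\le d$. Those that contain $T_i$ intersect in the line $\F T_i$. As $\dim E=s$, at most $s-1$ of them already have this intersection. We list all lines that are intersections of at most $s-1$ of these subspaces, the empty intersection being $E$. By trial division we keep the lines spanned by a product of forms from $\MC$. Finally we try all $s$-tuples of these lines, and solve a linear system to write $g$ as a sum of one element from each. The true gates give a solution, and by Theorem \ref{unique} every solution consists of the true gates.
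\end{proof}

\subsection{Hard Case: Finding the Candidates}\label{cand}

We first define a property that can be tested and that distinguishes few gates from many.

\begin{definition}[Dependent, Thin]\label{thin}
Let $g$ be a polynomial in $m$ variables, let $j\ge0$, and put $t=\binom{j+1}2$. We call $g$ \emph{$j$-dependent over $\MC$} if for every admissible $(\gamma_0,\dots,\gamma_j)$ there are $A_\nu\in\MA_{t-\nu}(\MC)$, not all zero, with
\[
\sum_{\nu=0}^jA_\nu\,\partial^{\gamma_\nu}g=0.
\]
We omit $\MC$ when it consists of all normal forms. We call $g$ \emph{$k$-thin} if there are $j\le k$ and an $m\times m$ matrix $M$ of rank at least $m-\rho_k$ such that the polynomial $u\mapsto g(a+Mu)$ is $j$-dependent for a Zariski dense set of $a\in\K^m$.
\end{definition}

Note that $0$-dependent means zero. A \emph{family} is a polynomial $F\in\F[p,x]$ with a constant number of parameters $p$. When $p$ is given values in $\K$, we write $F_p\in\K[x]$ for the result. The next theorem takes the place of Brill's equations. It and the lemma after it are proved in Appendix \ref{apptest}.

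\begin{theorem}[Test for few gates]\label{test}
Fix $k\ge0$. Given a family $F$, one can compute in $poly(\deg F)$ steps a quantifier-free formula over $\F$ defining a set $Z$ of parameter values such that
\[
F_p\text{ is a sum of at most $k$ gates}\ \Longrightarrow\ p\in Z\ \Longrightarrow\ F_p\text{ is $k$-thin}.
\]
\end{theorem}

\begin{lemma}[Thin restrictions are rare]\label{rare}
Suppose $f\in\K[x_1,\dots,x_m]$ has a wide $(s,r)$-representation. There is a nonzero polynomial $\Psi$ with the following property. If $M$ is an $m\times m$ matrix of rank at least $m-r-1$ and $f(a+Mu)$ is $(s-1)$-thin, then $\Psi(a+Mu)$ is identically zero.
\end{lemma}

\begin{lemma}[Candidate polynomial]\label{candpoly}
For $f$ as in Theorem \ref{lowthm}, one can compute in $poly(d)$ steps a nonzero $P\in\F[x]$ that is divisible by every irreducible factor of every term.
\end{lemma}

\begin{proof}
Apply Theorem \ref{test} with $k=s-1$ to the family $f(a+Mu)$, whose parameters are $(a,M)$. By Fact \ref{qe}, compute a quantifier-free formula for
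\[
S=\{a\in\K^m:\ \exists M,\ \rank M\ge m-r-1\text{ and }(a,M)\in Z\}.
\]
Let $P$ be the product of the nonzero polynomials in this formula. The formula has the same truth value at all points with $P(a)\ne0$. By Lemma \ref{rare}, $S$ lies in the zero set of $\Psi$, so this value is false. Thus $P$ vanishes on $S$.

Now let $a\in\K^m$ be a zero of a term $T_i=G_ih_i$. If $h_i(a)=0$, choose $M$ with image $H^\perp$. Otherwise $\ell(a)=0$ for some $\ell\in\ML(G_i)$, and we choose $M$ with image $(H+\K\vec\ell)^\perp$. In both cases the substitution $x=a+Mu$ makes every $h_j$ constant and makes $T_i$ zero. So $f(a+Mu)$ is a sum of at most $s-1$ gates, and $a\in S$. Hence $P$ vanishes on all zeros of $T_i$. By the Nullstellensatz, $T_i$ divides a power of $P$.
\end{proof}

\subsection{The Complete Algorithm in Few Variables}\label{allcases}

For a split function $T$, let $\rk_HT$ be the dimension of the span of $\{\vec\ell:\ell\in\ML(T)\}$ modulo $H$.

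\begin{lemma}[Generic cosets]\label{coset}
Let $\MC$ be a finite set of normal forms, and let $H$ be a space of linear polynomials. For $a$ outside a union of at most $|\MC|^2$ hyperplanes, the following hold on $a+H^\perp$. The forms of $\MC$ with $\vec\ell\in H$ become nonzero constants, and the other forms become pairwise non-proportional forms. Consequently, a split function $T$ with $\ML(T)\subseteq\MC$ restricts to a split function of rank $\rk_HT\ge\rk T-\dim H$.
\end{lemma}

\begin{proof}
Require $\ell(a)\ne0$ for all $\ell\in\MC$. Suppose $\ell\ne\ell'$ have linear parts outside $H$, and $\ell=c\ell'$ on the coset. Then $\vec\ell-c\vec\ell'\in H$, which determines $c$, and the nonzero polynomial $\ell-c\ell'$ vanishes at $a$. This excludes at most one hyperplane for each pair.
\end{proof}

\begin{mdframed}
\textbf{Algorithm 1: FewVariables$(f,s,r,d)$}
\begin{enumerate}
\item Compute $P$ by Lemma \ref{candpoly}, and factor it over $\F$.
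\item For each space $H'$ of dimension at most $r$ that is a sum of at most $r$ spaces $\Ess(g')$, with $g'$ an irreducible factor of $P$, do the following.
\begin{enumerate}
\item Let $\MC$ be the set of normal forms $\ell\mid P$ over $\F$ with $\vec\ell\notin H'$. Find $a\in\Z^m$ with $P(a)\ne0$ such that the forms of $\MC$ are pairwise non-proportional on $\Lambda=a+H'^{\perp}$.
\item Apply Lemma \ref{easylemma} to $f|_\Lambda$ and the normalized restrictions of $\MC$. In each gate found, replace every form by the element of $\MC$ it came from. Call the results $G_1',\dots,G_s'$.
\item Solve the linear system $f=\sum_iG_i'h_i'$ for $h_i'\in\F[H']$ with $\deg(G_i'h_i')\le d$. If it has a solution, return the nonzero products $G_i'h_i'$.
\end{enumerate}
If a step fails, go on to the next $H'$. If none is left, report failure.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem \ref{lowthm}]
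\emph{Correctness.} Any output is the list of terms of an $(s',r)$-representation with $s'\le s$, so it is correct by Theorem \ref{unique}. It remains to see that some $H'$ succeeds.

Take $H'=\sum_i\Ess(h_i)\subseteq H$. This space is a sum of spaces $\Ess(g')$ over irreducible factors $g'$ of the $h_i$. At most $r$ of them suffice, and they all divide $P$. So $H'$ is tried. Since $P(a)\ne0$, no term vanishes at $a$, and the $h_i$ are nonzero constants on $\Lambda$. The forms of $G_i$ with linear part in $H'$ are also nonzero constants there, and its other forms belong to $\MC$. As in Lemma \ref{coset}, $f|_\Lambda$ is a $(D_s+2r)$-separated sum of $s$ gates. Step (b) therefore finds, up to a scalar, the product $G_i'$ of the factors of $G_i$ with linear part outside $H'$. Then $T_i/G_i'\in\F[H']$, so the system in step (c) is solvable.

\emph{Running time.} We have $\deg P=poly(d)$, so there are polynomially many spaces $H'$. By Lemma \ref{coset}, the point $a$ only has to avoid a hypersurface of degree at most $\deg P+|\MC|^2$. We find it by searching a grid of polynomial size. The remaining steps take polynomial time by Fact \ref{factor} and Lemmas \ref{easylemma} and \ref{candpoly}.
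\end{proof}

The bound on the running time holds for every input of degree at most $d$, whether or not it has a wide representation.

\section{Reconstruction in Any Number of Variables}\label{high}

\subsection{Projection to a Low Dimensional Subspace}

Let $f=\sum_{i=1}^sT_i$, with $T_i=G_ih_i$ and $s\ge1$, be a wide $(s,r)$-representation over $\F$ in $n$ variables, of degree at most $d$. Let $m\ge D_s+3r+2$ be a constant. For $\alpha\in\Z$ and $j\in[n]$ define
\[
\phi(u)=V_m(\alpha)^\top u,\qquad\phi_j(u,z)=\phi(u)+ze_j,
\]
where $u=(u_1,\dots,u_m)$ and $e_j$ is the $j$-th unit vector. Composition with $\phi$ acts on linear parts as the matrix $V_m(\alpha)$. Call $\alpha$ \emph{good} if this matrix is injective on each of the following spaces:
\begin{enumerate}
\item the space $H$;
\item $\spn\{\vec\ell,\vec\ell'\}$, for all forms $\ell,\ell'$ dividing $T_1\cdots T_s$;
\item for each pair $i<i'$, one fixed space spanned by $D_s+3r+1$ independent linear parts of forms in $\ML(G_i/G_{i'})$.
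\end{enumerate}

\begin{lemma}\label{project}
Some $\alpha\in[3s^2d^2m^2n+1]$ is good. If $\alpha$ is good and $\psi$ is one of $\phi,\phi_1,\dots,\phi_n$, then $f\circ\psi$ has a wide $(s,r)$-representation over $\F$ with terms $T_i\circ\psi$. These terms are linearly independent.
\end{lemma}

\begin{proof}
There are at most $3s^2d^2$ spaces, each of dimension at most $m$. So the first statement follows from Fact \ref{gr}. Composition with $\phi_j$ is injective wherever composition with $\phi$ is, as one sees by setting $z=0$. By condition 1, $h_i\circ\psi\ne0$. By condition 2, distinct normal factors of the terms become non-proportional forms, so no new cancellation occurs in $G_i/G_{i'}$. Condition 3 then gives wideness, and Theorem \ref{indep} gives independence.
\end{proof}

As in \cite{KS11}, this yields an identity test.

\begin{corollary}\label{pit}
Fix $k$ and $r$. Suppose an $n$-variate polynomial has an $(s,r)$-representation over $\F$ of degree at most $d$, with $s\le k$. Then $n\cdot poly(d)$ deterministic queries decide whether it is zero.
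\end{corollary}

\begin{proof}
If it is nonzero, Lemma \ref{merge} gives a wide $(s',r')$-representation with $1\le s'\le k$ and $r'\le4^k(r+D_k)$. Take $m=D_k+3\cdot4^k(r+D_k)+2$. By Lemma \ref{project}, its composition with $\phi$ is nonzero for some $\alpha\in[3k^2d^2m^2n+1]$. Evaluate each of these compositions on $\{0,\dots,d\}^m$.
\end{proof}

\subsection{Lifting from the Low Dimensional Subspace}

\begin{lemma}\label{lift}
Given $s$, $r$, a good $\alpha$ and blackbox access to $f$, one can compute in $n^2\,poly(d)$ steps every term $T_i$, written as a product of forms times a polynomial in a basis of a subspace of $H$.
\end{lemma}

\begin{proof}
Interpolate $f\circ\phi$ and all $f\circ\phi_j$, and run Algorithm 1 on each. By Lemma \ref{project} and Theorem \ref{lowthm} we obtain the sets $\{T_i\circ\phi\}_i$ and $\{T_i\circ\phi_j\}_i$. The $T_i\circ\phi$ are distinct, so setting $z=0$ matches these sets with one another.

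Fix a term $T$, and write $T=Gh$, where $G$ is a product of forms over $\F$ and $h$ has no factor of degree one over $\F$. Then $h\in\F[H]$. Scale each form $\ell$ of $G$ so that $\ell\circ\phi$ is normal, and move the scalars into $h$. Composition with $\phi$ or $\phi_j$ is injective on $H$, so $h\circ\phi$ and $h\circ\phi_j$ have no factor of degree one over $\F$ either. The factors of degree one of $T\circ\phi_j$ are therefore exactly the polynomials
\[
\ell\circ\phi+\vec\ell(e_j)\,z,\qquad\ell\mid G,
\]
with their multiplicities in $G$. Distinct $\ell$ have distinct $\ell\circ\phi$. So factoring reveals all coefficients $\vec\ell(e_j)$ of each $\ell$, and its constant term is $(\ell\circ\phi)(0)$. This determines $G$, and division gives $h\circ\phi$ and all $h\circ\phi_j$.

Compute a basis $\lambda_1,\dots,\lambda_e$ of $\Ess(h\circ\phi)$, and write $h\circ\phi=\eta(\lambda_1,\dots,\lambda_e)$. By injectivity on $H$, there are unique $y_c\in H$ with $y_c\circ\phi=\lambda_c$, and $h=\eta(y_1,\dots,y_e)$. The chain rule gives
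\[
\frac{\partial(h\circ\phi_j)}{\partial z}\Big|_{z=0}
=\sum_{c=1}^ey_c(e_j)\,(\partial_c\eta)(\lambda_1,\dots,\lambda_e).
\]
The polynomials $\partial_c\eta$ are linearly independent, by the minimality of $\Ess(h\circ\phi)$. So this linear system determines the coefficients $y_c(e_j)$. In total we made $n\cdot poly(d)$ queries, and each query point takes $O(n)$ steps to write down.
\end{proof}

\subsection{The Final Algorithm and Its Time Complexity}

\begin{mdframed}
\textbf{Algorithm 2: Reconstruct$(f,n,d)$}
\begin{enumerate}
\item Test whether $f=0$ by Corollary \ref{pit}. If so, return the empty sum.
\item For $r=0,\dots,4^kD_k$, and within that for $s=1,\dots,k$, put $m=D_s+3r+2$. For each $\alpha\in[3s^2d^2m^2n+1]$ do the following.
\begin{enumerate}
\item Run the procedure of Lemma \ref{lift}. Discard the attempt unless it produces an $(s,r)$-representation, of degree at most $d$, of some polynomial $f'$.
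\item Test whether $f-f'=0$ by Corollary \ref{pit}. If so, return the representation.
\end{enumerate}
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Correctness.} The polynomial $f-f'$ has a representation with at most $2k$ terms and $\dim H\le r$. So the test in step (b) is valid, and every output computes $f$. If $f\ne0$, Lemma \ref{merge} gives a wide representation for one of the pairs $(s,r)$ that we try. For this pair and a good $\alpha$, the attempt succeeds by Lemmas \ref{project} and \ref{lift}. This proves part 1.

Under the hypothesis of part 2, the circuit itself is a wide $(k',0)$-representation. The algorithm therefore stops with $r=0$ and $s\le k'$. By Theorem \ref{unique} it returns the gates of the circuit.

\emph{Running time.} There are $O_k(nd^2)$ attempts. Each takes $n^2d^{O_k(1)}$ steps for lifting, and the same for the identity test. Over $\Q$ or a fixed number field, the query points have polynomial bit length, and hence so do the answers. All later quantities come from interpolation, products of polynomially many polynomials or matrices, determinants, linear systems, quantifier elimination and factoring. The polynomials involved have a bounded number of variables, so each of these operations has polynomial bit complexity. They are composed to a depth that depends only on $k$. So the total bit complexity is polynomial.
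\end{proof}

\section{Conclusion and Future Work}

For every constant $k$, $\SPS(k)$ circuits in characteristic zero can be reconstructed in deterministic polynomial time, and the gates themselves are found when their pairwise ranks exceed a constant. The following questions remain.
\begin{itemize}
\item \textbf{Close gates.} Can one always output an ordinary $\SPS(k)$ circuit? Our method gives no information about the gates when the whole circuit has only a few variables.
\item \textbf{Dependence on $k$.} Uniqueness needs separation polynomial in $k$, while $D_k$ is exponential. We have also made no attempt to optimize the exponent of $d$.
\item \textbf{Finite fields.} Characteristic zero is used in Lemma \ref{hessian}, in the Wronskian criterion and in Appendix \ref{apptest}. It would be interesting to obtain polynomial time over the finite fields treated in \cite{SSV25}.
\end{itemize}

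\appendix

\section{Tools from Hessians and Wronskians}\label{apptools}

This appendix proves Theorem \ref{indep}. For a nonzero rational function $A$ and a normal form $\ell$, let $v_\ell(A)\in\Z$ be the exponent of $\ell$ in $A$. Put $\ini_\ell A=(A/\ell^{v_\ell(A)})|_{\ell=0}$. This is a nonzero rational function on the hyperplane $\ell=0$. The map $\ini_\ell$ is multiplicative, and it takes split functions to split functions.

Let $\deg A$ be the degree of the numerator minus that of the denominator. If the denominator is a product of forms, then
\begin{equation}\label{degree}
\sum_\ell v_\ell(A)\le\deg A.
\end{equation}

\subsection{The Hessian of a Split Function}

We view linear parts as column vectors. For $T=c\prod\ell^{e_\ell}$, the matrix of second derivatives of $\log T$ is
\[
\Hess(T)=-\sum_{\ell\in\ML(T)}e_\ell\,\frac{\vec\ell\,\vec\ell^{\,\top}}{\ell^2}.
\]

\begin{lemma}\label{hessian}
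The rank of $\Hess(T)$ over $\K(x)$ is $\rk T$.
\end{lemma}

\begin{proof}
The rank is clearly at most $\rk T$. The coefficients of $T$ generate a field that embeds in $\C$, so we may work over $\C$. Let $g=\sum_\ell e_\ell\vec\ell/\ell$, a map whose Jacobian matrix is $\Hess(T)$. For nonempty $S\subseteq\ML(T)$, the partial sum $g_S=\sum_{\ell\in S}e_\ell\vec\ell/\ell$ is the logarithmic gradient of a nonconstant function, so it is not identically zero. Choose a point $a$ at which no $\ell\in\ML(T)$ vanishes, no $g_S$ vanishes, and $\Hess(T)$ has its generic rank. Let $K$ be the kernel of $\Hess(T)(a)$.

We recall the classical argument that the fibres of a gradient map are linear. Near $a$ the map $g$ has constant rank. So its local image is a manifold $Y$, and its fibre through $a$ is a manifold whose tangent space at a point $a'$ is $\ker\Hess(T)(a')$. The matrix is symmetric, so this kernel is the annihilator of its image under the standard bilinear form. That image is the tangent space of $Y$ at $g(a')=g(a)$. Hence the fibre has tangent space $K$ at all of its points, and it coincides with $a+K$ near $a$.

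Let $v\in K$, and put $\mu_\ell=\vec\ell(v)/\ell(a)$. By the previous paragraph, the rational function
\[
\tau\longmapsto g(a+\tau v)=\sum_\ell\frac{e_\ell\,\vec\ell/\ell(a)}{1+\mu_\ell\tau}
\]
is constant. Suppose $S=\{\ell:\mu_\ell=\mu\}$ is nonempty for some $\mu\ne0$. Since $g_S(a)\ne0$, the function has a pole at $\tau=-1/\mu$, a contradiction. So $\vec\ell(v)=0$ for all $\ell\in\ML(T)$, and $K$ has codimension at least $\rk T$.
\end{proof}

Example \eqref{collapse} shows that $\ini_\ell$ can destroy all of the rank. The next lemma bounds the total loss over many hyperplanes.

\begin{lemma}\label{count}
Let $T$ be split with $\kappa=\rk T\ge1$, and put $\kappa_\ell=\rk(\ini_\ell T)$. For every finite set $\MP$ of normal forms,
\[
\sum_{\ell\in\MP}(\kappa-\kappa_\ell-3)<2\,|\ML(T)\setminus\MP|.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{hessian}, $\Hess(T)$ has a nonzero $\kappa\times\kappa$ minor $J$. It has degree at most $-2\kappa$, and its poles lie in $\ML(T)$. We claim that for every normal form $\ell$,
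\begin{equation}\label{order}
v_\ell(J)\ge-2\qquad\text{and}\qquad v_\ell(J)\ge\kappa-\kappa_\ell-3.
\end{equation}
Under an affine change of coordinates, each $\kappa\times\kappa$ minor becomes a constant linear combination of such minors. So it suffices to prove both bounds for all $\kappa\times\kappa$ minors, in coordinates where $\ell=x_1$.

Write $T=x_1^eT'$ with $v_{x_1}(T')=0$. The matrix $X=\Hess(T')$ has no pole along $x_1=0$, and $\Hess(T)$ is obtained from it by adding $-e/x_1^2$ to the $(1,1)$ entry. Let $X'$ be $X$ without its first row and column. On $x_1=0$, the matrix $X'$ restricts to $\Hess(\ini_\ell T)$, which has rank $\kappa_\ell$. So $X$ restricts to a matrix of rank at most $\kappa_\ell+2$.

If a matrix has no pole along $x_1=0$ and has rank at most $q$ there, then its $j\times j$ minors vanish to order at least $\max(0,j-q)$. This follows from the Smith normal form over the local ring of the hyperplane. Now a $\kappa\times\kappa$ minor of $\Hess(T)$ equals the corresponding minor of $X$, plus possibly $\pm e/x_1^2$ times a $(\kappa-1)\times(\kappa-1)$ minor of $X'$. The first summand has order at least $\max(0,\kappa-\kappa_\ell-2)$. The second has order at least $\max(0,\kappa-1-\kappa_\ell)-2$. This proves \eqref{order}.

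Use the second bound of \eqref{order} on $\MP$, the first on $\ML(T)\setminus\MP$, and $v_\ell(J)\ge0$ elsewhere. With \eqref{degree} we get
\[
\sum_{\ell\in\MP}(\kappa-\kappa_\ell-3)-2|\ML(T)\setminus\MP|\le\deg J\le-2\kappa<0.\qedhere
\]
\end{proof}

\subsection{A Rank Bound for Quotients}

Let $\MA_{t,w}\subseteq\MA_t$ be the span of the products $1/(\ell_1\cdots\ell_j)$, $j\le t$, that involve at most $w$ distinct normal forms. Thus $\MA_t=\MA_{t,t}$. These spaces are invariant under affine changes of coordinates.

\begin{lemma}\label{initial}
Let $0\ne A\in\MA_{t,w}$ and $\nu=v_\ell(A)$. Then $t+\nu\ge0$ and $\ini_\ell A\in\MA_{t+\nu,w}$. If $\nu<0$, then $w\ge1$ and $\ini_\ell A\in\MA_{t+\nu,w-1}$.
\end{lemma}

\begin{proof}
Take coordinates with $\ell=x_1$. Then $\ini_\ell A$ is the coefficient of $x_1^\nu$ in the Laurent expansion of $A$. Each product in $A$ has the shape
\[
x_1^{-e}\prod_{i=1}^{j-e}(\bar\ell_i+a_ix_1)^{-1},\qquad0\le e\le j\le t,
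\]
where each $\bar\ell_i$ is a form in the other variables or a nonzero constant. Expand the factors as geometric series. The coefficient of $x_1^\nu$ is zero unless $\nu\ge-e$. In that case it is a linear combination of products of $(j-e)+(\nu+e)=j+\nu$ factors $1/\bar\ell_i$. If $\nu<0$, only products with $e\ge1$ contribute, and these contain at most $w-1$ distinct forms other than $\ell$. Finally, some product contributes because $\ini_\ell A\ne0$, and this gives the two inequalities.
\end{proof}

\begin{theorem}\label{quotient}
If a split function $T$ equals $A/B$ with $A\in\MA_{t_1}$ and $B\in\MA_{t_2}$, then $\rk T\le4(t_1+t_2)$.
\end{theorem}

\begin{proof}
We show that $A\in\MA_{t_1,w_1}$ and $B\in\MA_{t_2,w_2}$ imply
\[
\rk T\le2(t_1+t_2+w_1+w_2),
\]
by induction on the number of variables. If $\kappa=\rk T$ is zero there is nothing to prove, and this covers the case of no variables. Assume $\kappa\ge1$.

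Let $\MP$ be the set of normal forms that are poles of $A$ or of $B$, and put $\sigma_\ell=v_\ell(A)+v_\ell(B)$. For $\ell\notin\MP$ both orders are nonnegative. If moreover $\ell\in\ML(T)$, then they differ, so $\sigma_\ell\ge1$. Since $A$ and $B$ have degree at most $0$, \eqref{degree} gives $\sum_\ell\sigma_\ell\le0$. Hence
\[
|\ML(T)\setminus\MP|\le\sum_{\ell\notin\MP}\sigma_\ell\le-\sum_{\ell\in\MP}\sigma_\ell.
\]
With Lemma \ref{count}, this gives $\sum_{\ell\in\MP}(\kappa-\kappa_\ell-3+2\sigma_\ell)<0$. The summands are integers, so some $\ell\in\MP$ satisfies
\[
\kappa\le\kappa_\ell+2-2\sigma_\ell.
\]
For this $\ell$ we have $\ini_\ell T=\ini_\ell A/\ini_\ell B$, and at least one of $v_\ell(A)$, $v_\ell(B)$ is negative. Lemma \ref{initial} and the induction hypothesis give
\[
\kappa_\ell\le2(t_1+t_2+\sigma_\ell+w_1+w_2-1).
\]
Combining the last two inequalities completes the induction.
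\end{proof}

\subsection{Proof of the Independence Theorem}

\begin{lemma}\label{minimal}
Let $F_i=G_iA_i$ for $i\in[q]$, with $G_i$ split and $0\ne A_i\in\MA_t$. If $F_1,\dots,F_q$ is a minimal linearly dependent family over $\K$, then $\rk(G_i/G_j)\le\beta(q,t)$ for all $i,j$.
\end{lemma}

\begin{proof}
We have $q\ge2$, and by symmetry it suffices to treat $G_1/G_2$. Write $\sum_ic_iF_i=0$ with all $c_i\ne0$. By Fact \ref{wronsk}, some admissible $\Gamma$ has $W_\Gamma(F_2,F_3,\dots,F_q)\ne0$. Multilinearity gives
\[
c_1W_\Gamma(F_1,F_3,\dots,F_q)=-c_2W_\Gamma(F_2,F_3,\dots,F_q).
\]
By \eqref{deriv}, the left side is $G_1G_3\cdots G_q\,B$ and the right side is $G_2G_3\cdots G_q\,A$, where $A$ and $B$ are nonzero elements of $\MA_{t'}$ and $t'=(q-1)t+\binom{q-1}2$. So $G_1/G_2=A/B$. By Theorem \ref{quotient} its rank is at most $8t'=\beta(q,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
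Suppose some $A_i$ is nonzero, and restrict the identity to $a+H^\perp$ for generic $a$. The finitely many coefficients from $\K(H)$ become constants, and each nonzero $A_i$ becomes a nonzero element of $\MA_t$. By Lemma \ref{coset}, the $G_i$ become split functions whose quotients have rank greater than $\beta(s,t)$. The nonzero summands contain a minimal dependent family, of some size $q$ with $2\le q\le s$. Since $\beta(q,t)\le\beta(s,t)$, this contradicts Lemma \ref{minimal}.
\end{proof}

\section{Recognizing Sums of Few Gates}\label{apptest}

This appendix proves Lemma \ref{rare} and Theorem \ref{test}.

\subsection{Structure of Dependent and Thin Polynomials}

\begin{lemma}\label{complete}
A sum of $k\ge1$ gates with supports in $\MC$ is $k$-dependent over $\MC$.
\end{lemma}

\begin{proof}
Let $g=\sum_iT_i$ and $t=\binom{k+1}2$, and let $(\gamma_0,\dots,\gamma_k)$ be admissible. The $k\times(k+1)$ matrix $B=(\partial^{\gamma_\nu}T_i/T_i)_{i,\nu}$ has the entries of column $\nu$ in $\MA_\nu(\MC)$. Take a nonsingular submatrix of maximal size, and adjoin one more column. The signed maximal minors of the result, padded with zeros, form a nonzero vector $(A_\nu)$ in the kernel of $B$. The minor $A_\nu$ does not use column $\nu$, so $A_\nu\in\MA_{t-\nu}(\MC)$. Finally, $\sum_\nu A_\nu\partial^{\gamma_\nu}g=\sum_iT_i\sum_\nu B_{i\nu}A_\nu=0$.
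\end{proof}

\begin{lemma}\label{sound}
Let $s\ge1$. If $g$ has a $\bigl(\rho_{s-1}+r+\beta(s,\binom s2)\bigr)$-separated $(s,r)$-representation, then $g$ is not $(s-1)$-thin.
\end{lemma}

\begin{proof}
Suppose $j\le s-1$ and $M$ witness that $g$ is thin. The map $u\mapsto a+Mu$ is an affine surjection onto a coset of codimension at most $\rho_{s-1}$, and composition with an affine surjection preserves the rank of a split function. By Lemma \ref{coset}, for generic $a$ the polynomial $g'(u)=g(a+Mu)$ has an $\bigl(r+\beta(s,\binom s2)\bigr)$-separated $(s,r)$-representation. By density we can choose such an $a$ for which $g'$ is also $j$-dependent. Let $T_1,\dots,T_s$ be the terms of this representation, and let $H$ be its space.

The $T_i$ are linearly independent by Theorem \ref{indep}. So some admissible $\Gamma=(\gamma_0,\dots,\gamma_j)$ has $W_\Gamma(T_1,\dots,T_{j+1})\ne0$. Let $(A_\nu)$ be a nonzero relation for $g'$ and $\Gamma$, as in Definition \ref{thin}. By \eqref{deriv}, $B_{i\nu}=\partial^{\gamma_\nu}T_i/T_i$ lies in $\K(H)\MA_\nu$. Hence
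\[
\sum_{i=1}^sT_i\sum_{\nu=0}^jB_{i\nu}A_\nu=0,
\]
and the inner sums lie in $\K(H)\MA_t$ with $t=\binom{j+1}2\le\binom s2$. By Theorem \ref{indep} they all vanish. But the first $j+1$ rows of $(B_{i\nu})$ form a nonsingular matrix. So all $A_\nu$ are zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rare}]
Let $\Psi$ be the product of the terms $T_i$ and, for each pair $i<j$, the numerator of a nonzero minor of $\Hess(G_i/G_j)$ of size $\rk(G_i/G_j)$. Such minors exist by Lemma \ref{hessian}.

Suppose $\Psi(a')\ne0$ at some point $a'=a+Mu_0$. Then no term vanishes under the substitution $x=a+Mu$, so we obtain an $(s,r)$-representation of $f(a+Mu)$. The Hessian of the logarithm of $(G_i/G_j)(a+Mu)$ at $u_0$ is $M^\top\Hess(G_i/G_j)(a')\,M$. Each multiplication by $M$ lowers the rank by at most $r+1$. So the substituted quotient has rank greater than
\[
D_s+3r-2(r+1)=\rho_{s-1}+r+b_s-2.
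\]
For $s\ge2$ we have $b_s-\beta(s,\binom s2)=8s(s-1)\ge2$, and for $s=1$ there are no pairs to check. By Lemma \ref{sound}, $f(a+Mu)$ is not $(s-1)$-thin.
\end{proof}

\subsection{Constructing the Test}

To \emph{compute} a set means to compute a quantifier-free formula for it over $\F$. We need three routines. In each of them the number of variables and parameters is constant.

\begin{lemma}[Ranks]\label{ranks}
Given a matrix $X$ over $\F[p]$ and an integer $e$, the set $\{p:\rank X(p)\ge e\}$ can be computed in polynomially many steps.
\end{lemma}

\begin{proof}
Apply Fact \ref{gr} to the column space and then to the row space. It shows that $\rank X(p)\ge e$ if and only if $\det\bigl(V_e(\alpha)X(p)V_e(\alpha')^\top\bigr)$ is a nonzero polynomial in $\alpha,\alpha'$. Compute this determinant in $\F[p,\alpha,\alpha']$ by interpolation. The condition says that one of its coefficients in $\F[p]$ is nonzero at $p$.
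\end{proof}

Let $q\in\F[p,z]$ have positive degree in $z$. We say that $q$ is \emph{regular at $p$} if its leading coefficient in $z$ does not vanish at $p$.

\begin{lemma}[Finite fibres]\label{fibres}
Given a quantifier-free formula for a set $Y$ of pairs $(p,z)$, with $z$ a single variable, one can compute in polynomially many steps a list of polynomials $q\in\F[p,z]$ with the following property. Whenever $Y_p=\{z:(p,z)\in Y\}$ is finite, some $q$ in the list is regular at $p$ and $q(p,\cdot)$ vanishes on $Y_p$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_N$ be the polynomials in the formula, and write $z\prod_\nu(g_\nu+\varepsilon)=\sum_iq_i(p,z)\varepsilon^i$. For all $i$ and $e$, list the truncation of $q_i$ to its terms of degree at most $e$ in $z$, provided that it has positive degree in $z$.

Suppose $Y_p$ is finite, and exactly $i$ of the $g_\nu(p,\cdot)$ are identically zero. Then $q_i(p,\cdot)$ is $z$ times the product of the others. The formula has the same truth value at all non-roots of $q_i(p,\cdot)$, and this value is false because $Y_p$ is finite. The truncation of $q_i$ at $e=\deg q_i(p,\cdot)$ is the required polynomial.
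\end{proof}

If $q$ is regular at $p$, let $\MC(q,p)$ be the finite set of normal forms
\[
x_i+\zeta_{i+1}x_{i+1}+\dots+\zeta_mx_m+\zeta_0,\qquad i\in[m],
\]
in which every $\zeta_j$ is a root of $q(p,\cdot)$. The next lemma lets us work with this set without finding any roots.

\begin{lemma}[Spanning sets]\label{spanning}
Given $q$ and a constant $t$, one can compute in polynomially many steps a polynomial $Q\in\F[p,x]$ and lists $\mathcal N_0,\dots,\mathcal N_t\subset\F[p,x]$ with the following property. If $q$ is regular at $p$, then $Q(p,\cdot)\ne0$, and for each $e\le t$ the list $\mathcal N_e$ evaluated at $p$ spans $Q(p,\cdot)\,\MA_e(\MC(q,p))$.
\end{lemma}

\begin{proof}
Let $N=\deg_zq$, and let $\lambda\in\F[p]$ be the leading coefficient. Fix $i\in[m]$, and put $I=\{0,i+1,\dots,m\}$ and $x_0=1$. For $\mu\in\{0,\dots,N-1\}^I$ define
\[
\omega_{i,\mu}=\sum_\zeta\frac{\zeta^\mu}{x_i+\sum_{j\in I}\zeta_jx_j},
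\]
where $\zeta$ runs over the $I$-tuples of roots of $q(p,\cdot)$, counted with multiplicity. Consider the matrix $(\zeta^\mu)$ with one column for each distinct tuple. It is a tensor power of a Vandermonde matrix with independent columns, so its own columns are independent. The multiplicities are nonzero in $\K$. Hence the $\omega_{i,\mu}$, for all $i$ and $\mu$, together with $1$ span $\MA_1(\MC(q,p))$.

Let $C$ be $\lambda$ times the companion matrix of $q/\lambda$, so that its entries lie in $\F[p]$. For $j\in I$, let $C_j$ act as $C$ on the $j$-th factor of $(\K^N)^{\otimes I}$. Triangularizing $C$ at $p$ shows that
\[
\operatorname{tr}\Bigl(\prod_{j\in I}C_j^{\mu_j}\cdot X_i^{-1}\Bigr)=\lambda^{|\mu|-1}\omega_{i,\mu},
\qquad X_i=\lambda x_i\,\mathrm{Id}+\sum_{j\in I}x_jC_j.
\]
The matrices have size at most $N^m$. By Cramer's rule we can compute the left side as a polynomial in $(p,x)$ divided by $\det X_i$. When $\lambda(p)\ne0$, this determinant is a nonzero polynomial in $x$. Take $Q=(\prod_i\det X_i)^t$, and let $\mathcal N_e$ consist of $Q$ times all products of at most $e$ of these fractions.
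\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Call the statement of the theorem $(\mathrm C_k)$. We prove it together with the two statements below. Each is asserted for every family $F$ with a constant number of parameters, and with a polynomial bound on the number of steps.
\begin{itemize}
\item[$(\mathrm A_k)$] For $k\ge1$, one can compute a list of polynomials $q\in\F[p,z]$ with the following property. Whenever $F_p$ has a wide $(k,0)$-representation, some $q$ in the list is regular at $p$ and $\MC(q,p)$ contains the supports of all its gates.
\item[$(\mathrm B_k)$] For $k\ge0$, one can compute a set $Z^0$ such that
\[
F_p\text{ has a wide $(k,0)$-representation}\ \Longrightarrow\ p\in Z^0\ \Longrightarrow\ F_p\text{ is $k$-dependent}.
\]
\end{itemize}
For $(\mathrm B_0)$ take $Z^0=\{p:F_p=0\}$. The induction consists of three implications.

\medskip\noindent\textbf{$(\mathrm B_0),\dots,(\mathrm B_k)$ imply $(\mathrm C_k)$.}
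For each $j\le k$, apply $(\mathrm B_j)$ to the family $F_p(a+Mu)$ with parameters $(p,a,M)$, and call the result $Z_j^0$. Let $Z$ be the set of $p$ for which there are $j\le k$ and $M$ of rank at least $m-\rho_k$ such that $\{a:(p,a,M)\in Z_j^0\}$ is Zariski dense. If $F_p$ is a sum of at most $k$ gates, then $p\in Z$ by part 2 of Lemma \ref{merge}, with $M$ any matrix whose image is $L$. If $p\in Z$, then $F_p$ is $k$-thin by definition.

To compute $Z$, note that a constructible set $S\subseteq\K^m$ is dense if and only if some $m+1$ translates of $S$ cover $\K^m$. Indeed, the complement of a dense constructible set lies in a hypersurface. Intersecting this hypersurface with $m$ successive generic translates lowers the dimension each time, and leaves the empty set. Conversely, finitely many translates of a proper closed set cannot cover $\K^m$. So $Z$ has a first-order definition with a bounded number of variables and quantifiers, and Fact \ref{qe} applies.

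\medskip\noindent\textbf{$(\mathrm C_{k-1})$ implies $(\mathrm A_k)$.}
Apply $(\mathrm C_{k-1})$ to the family $F_p(a+Mu)$, and call the result $Z'$. Say that a normal form $\ell$ \emph{passes at $p$} if there are $a$ and $M$ with
\[
\rank M=m-1,\qquad\ell(a+Mu)\equiv0,\qquad(p,a,M)\in Z'.
\]
By Fact \ref{qe}, compute the set $Y$ of pairs $(p,z)$ such that $z$ is a coefficient of a form that passes at $p$.

Suppose $F_p$ has a wide $(k,0)$-representation. On the hyperplane of a factor of a gate, $F_p$ is a sum of at most $k-1$ gates. So every such factor passes. Conversely, if $\ell$ passes, then $F_p(a+Mu)$ is $(k-1)$-thin, and $a+Mu$ parametrizes the whole hyperplane $\ell=0$. By Lemma \ref{rare} with $r=0$, the form $\ell$ divides a fixed nonzero polynomial $\Psi$. So finitely many forms pass, and $Y_p$ is finite. Lemma \ref{fibres} now gives the list.

\medskip\noindent\textbf{$(\mathrm A_k)$ implies $(\mathrm B_k)$.}
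Let $Z^0$ be the set of $p$ for which some $q$ in the list is regular at $p$ and $F_p$ is $k$-dependent over $\MC=\MC(q,p)$. The first implication in $(\mathrm B_k)$ follows from Lemma \ref{complete}, and the second is immediate.

Put $t=\binom{k+1}2$. For an admissible $(\gamma_0,\dots,\gamma_k)$, a nonzero relation exists exactly when
\[
\dim\sum_{\nu=0}^k\MA_{t-\nu}(\MC)\,\partial^{\gamma_\nu}F_p\ <\ \sum_{\nu=0}^k\dim\MA_{t-\nu}(\MC).
\]
Multiply by the polynomial $Q$ of Lemma \ref{spanning}, and take coefficient vectors with respect to $x$. Each of the $k+2$ dimensions then becomes the rank of an explicit matrix over $\F[p]$ of polynomial size. There are polynomially many tuples of possible ranks, and a constant number of admissible sequences. So Lemma \ref{ranks} lets us compute $Z^0$.

\medskip
The number of recursive calls depends only on $k$. Each call adds at most $m+m^2$ parameters and increases the size of the data polynomially. So the whole construction takes polynomially many steps.
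\end{proof}

\section{Proofs from Section \ref{intro}}\label{appintro}

\begin{proof}[Proof of Lemma \ref{merge}]
To \emph{merge} two terms $G_ih_i$ and $G_{i'}h_{i'}$, put
\[
G=\gcd(G_i,G_{i'}),\qquad H'=H+\spn\{\vec\ell:\ell\in\ML(G_i/G_{i'})\}.
\]
Their sum is $Gh$ with $h\in\K[H']$. Replace the two terms by $Gh$, or delete both if $h=0$, and replace $H$ by $H'$. This lowers the number of terms, keeps the field of definition, and does not raise the degree. It raises $\dim H$ by $\rk_H(G_i/G_{i'})$.

For part 1, suppose the current $(s,r)$-representation is not wide. Merge a pair of rank at most $D_s+3r$, and replace $r$ by $4r+D_s$. This multiplies $r+D_k$ by at most $4$. After at most $k$ merges the representation is wide.

For part 2, start with $H=0$. While there are $j$ terms and some pair has $\rk_H(G_i/G_{i'})\le D_j$, merge that pair. Each value of $j$ occurs at most once, so at the end $\dim H\le\rho_k$. Take $L=H^\perp$. On a generic coset of $L$ the $h_i$ are nonzero constants. By Lemma \ref{coset}, the $j$ remaining terms restrict to gates whose quotients have rank greater than $D_j$.
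\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let the two representations have terms $T_i$ and $T_j'$, and spaces $H$ and $H'$. Restrict to $a+(H+H')^\perp$ for generic $a$. All terms become gates, and $T_i$ and $T_j'$ become equal only if they were already equal. By Lemma \ref{coset}, the quotients of distinct restricted $T_i$ have rank greater than $b_s$. Also $b_s\ge8(s-1)(2s-1)=\beta(2s,0)$.

The restricted gates $T_1,\dots,T_s,-T_1',\dots,-T_{s'}'$ are nonzero vectors with sum zero. Partition them into the connected components of their linear matroid. Two distinct members lie in the same component exactly when some minimal dependent subfamily contains both, and the spans of the components form a direct sum \cite[Chapter 4]{Oxl11}. So each component sums to zero. By Lemma \ref{minimal} with $t=0$, the $T_i$ lie in $s$ different components. Each of these must contain some $-T_j'$. Since $s'\le s$, each contains exactly one, and $s'=s$. So the terms agree in pairs on the coset, and hence everywhere.
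\end{proof}

\end{document}
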